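\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\Lg}{\mathfrak{L}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\gh}{\mathrm{gh}}
\newcommand{\fn}{\mathrm{fn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\del}{\partial}
\newcommand{\ot}{\otimes}

\begin{document}

\begin{center}
{\bf THE BETTI NUMBERS OF THE VERTEX OPERATOR\\ WEIL ALGEBRA IN TYPE A}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract}

{\it We compute the dimension of the semi-infinite cohomology of the vertex operator Weil algebra of $\gl_N$ and $\sll_N$ in every weight, symmetric degree and ghost number. The relative cohomology is the chiral algebra of ${\cal N}=4$ super Yang-Mills theory, so this counts its operators with no cancellation between bosons and fermions. The generating function is a finite sum over the partitions of $N$, whose terms are products of theta functions over hooks and contents. More generally, we express the Poincar\'e series of the relative cohomology of the Lie superalgebra $\gl_N\ot\C[z]\ot\wedge(\xi_1,\xi_2)$, in all four gradings, as a single constant term. Both formulas come from an isomorphism with a second BRST reduction. That reduction is concentrated in ghost number zero, and the original ghost number reappears in it as a fermion number.}

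\bigskip
{\bf 1 Introduction}

The {\it vertex operator Weil algebra (VOWA)} $\W$ of a Lie algebra $\g$ is the semi-infinite Weil complex {\bf [FF]} of its loop algebra. It is a $\beta\gamma bc$-system with a BRST differential $Q$, and in {\bf [A1]}, Section~4.2.1, it is the chief source of vertex operator Batalin-Vilkovisky algebras. Its cohomology in weight zero is that of the classical Weil algebra. Akman found infinitely many classes of positive weight, and asked in {\bf [A2]}, Section~5, for generators of the cohomology and for its dimensions. We settle the question of dimensions for $\gl_N$ and $\sll_N$.

The problem has since arisen in gauge theory. The cohomology $V$ of $\W$ relative to $\g$ is the vertex operator superalgebra (VOSA) attached in {\bf [BLL]} to four dimensional ${\cal N}=4$ Yang-Mills theory. Its Euler characteristic, the {\it Schur index}, is known exactly {\bf [BDF]}. The individual dimensions have been studied by computer for small $N$ and low weight {\bf [CLW]}. Generators were conjectured in {\bf [BLL, BMR]}, and strong generation for $\sll_N$ is the subject of the recent paper {\bf [He]}. Generators do not determine dimensions, however, since they satisfy many relations.

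The classical limit of $V$ is the relative cohomology $H^*(\Lg,\g)$ of the Lie superalgebra
\[ \Lg=\g\ot\C[z]\ot\wedge(\xi_1,\xi_2) \]
(see {\bf [CY]}). With one odd variable instead of two, this cohomology is given by the strong Macdonald theorem {\bf [FGT]} and is a free algebra. With two it is no longer free. To our knowledge, no formula for the dimensions of $V$ or of $H^*(\Lg,\g)$ has been available for general $N$.

Put $(x;q)=\prod_{n\geq 0}(1-xq^n)$ and $\theta(x)=(x;q)(q/x;q)$. Let $V^k_{n,m}$ be the part of $V$ of ghost number $k$, weight $n$ and symmetric degree $m$. We prove that for $\g=\gl_N$,
\[ \sum_{k,n,m}\dim V^k_{n,m}\,(-a)^kq^nt^m
= t^{-N(N-1)/2}\sum_{\lambda\vdash N}\ \prod_{(i,j)\in\lambda}
\frac{a^{i-1}t^{j-1}\,\theta(at^{i-j})}{(1-a^{h_{ij}})\,\theta(t^{h_{ij}})}, \]
where $h_{ij}$ is the hook length. The Schur index is the limit $a\to1$.

In Section~2.1 we define the VOWA and a {\it framed} version of it, which has extra bosons and fermions in the representation $\C^N$. Section~2.2 relates absolute, relative and classical cohomology. In Section~3.1 we show that the framed cohomology $V'$ lives in ghost number zero. Section~3.2 has the central result (Theorem~3.2): $V$ and $V'$ are isomorphic, and ghost number on $V$ corresponds to the number of framing fermions on $V'$. The framed differential preserves this fermion number, so every Betti number of $V$ becomes an Euler characteristic. Section~4.1 derives the Poincar\'e series of $H^*(\Lg,\g)$ (Theorem~4.1), Section~4.2 derives the formula above (Theorem~4.3), and Section~4.3 has examples. The method is special to type~A, and we do not compute the dimensions for other simple Lie algebras.

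Several ideas are borrowed. The framing, and the use of a chart on which the framing vector is cyclic, come from Arakawa, Kuwabara and M\"oller {\bf [AKM]}. They perform the framed reduction as a sheaf on the Hilbert scheme of points, prove a vanishing theorem for that sheaf, and find the Schur index as a supercharacter. We work with the unlocalized reduction and compare it directly with $V$. Localization of such reductions is also studied in {\bf [ADS]}, and the case $N=1$ of the comparison is familiar from {\bf [CCG]}. Proposition~2.4 is the K\"ahler argument of {\bf [FGZ]} in the form given by Beem and Garner {\bf [BG]}; we include the proof because our complex has extra fermions. The use of Frobenius' determinant follows {\bf [BDF]}. The expansion over forests in Section~4.2 is in the spirit of {\bf [LV]}, and sums over partitions of a similar shape occur for sphere partition functions in {\bf [GO]}.

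For VOSA's we refer to {\bf [FHL]}. We write $v(z)=\sum v_{(k)}z^{-k-1}$, and also $v(z)=\sum v_rz^{-r-\Delta}$ if $v$ has conformal weight $\Delta$. Brackets of operators are supercommutators, repeated indices are summed, and all operator products are computed by Wick's theorem.

\bigskip
{\bf 2 The Weil Algebra and Its Framed Version}

{\it 2.1 Definitions}

Let $G=GL_N$ and $\g=\gl_N$. Choose a basis $e_A$ of Hermitian matrices, orthonormal for the trace form. Then $[e_A,e_B]=if_{ABC}e_C$ with $f$ real and totally antisymmetric.

The VOWA $\W$ is the free field algebra on even fields $\gamma^A,\beta^A$ and odd fields $c^A,b^A$. The {\it framing algebra} $\A$ is the free field algebra on even fields $I^i,J_i$ and odd fields $\psi^i,\chi_i$, where $1\leq i\leq N$. The nonzero contractions are
\[ \beta^A(z)\gamma^B(w)\sim b^A(z)c^B(w)\sim\frac{\delta^{AB}}{z-w},\qquad
J_i(z)I^j(w)\sim\chi_i(z)\psi^j(w)\sim\frac{\delta_i^j}{z-w}. \]
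We regard $\gamma,I,\psi$ as linear coordinates on $\g\oplus\C^N\oplus\Pi\C^N$, and $\beta,J,\chi$ as their momenta.

Let $\mu_A$ be the quadratic current which generates the action of $e_A$ on these six kinds of fields, and let $\mu_A^{\gh}$ be the current acting on $c,b$. The differential of $\W\ot\A$ is
\[ Q=\operatorname{Res}_z\big(c^A\mu_A+\tfrac12:c^A\mu_A^{\gh}:\big). \]
That of $\W$ is obtained by omitting the framing fields. The level of $(\gamma,\beta)$ cancels that of $(c,b)$, and the level of $(I,J)$ cancels that of $(\psi,\chi)$. Hence $Q^2=0$ in both cases. Moreover $Qb^A=\mu_A+\mu_A^{\gh}$.

{\bf Definition 2.1} Let $F\subset\W$ be generated by $\gamma$, $\beta$, $\eta^+=\del c$ and $\eta^-=b$. The {\it relative complex} and the {\it framed complex} are
\[ C=F^G,\qquad C'=(F\ot\A)^G. \]
Their cohomologies are the VOSA's $V=H(C,Q)$ and $V'=H(C',Q)$.

These are subcomplexes, since each is the common kernel of the operators $b^A_0$ and $[Q,b^A_0]$. We use the following gradings.
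\[ \begin{array}{l|ccccccccc}
 & \gamma&\beta&I&J&\psi&\chi&c&\eta^+&\eta^-\\ \hline
\mbox{conformal weight }\Delta & \frac12&\frac12&\frac12&\frac12&\frac12&\frac12&0&1&1\\
\mbox{weight }n & 0&1&0&1&0&1&0&1&1\\
\mbox{symmetric degree }m & 1&-1&0&0&0&0&0&0&0\\
\mbox{ghost number }\gh & 0&0&0&0&0&0&1&1&-1\\
\mbox{fermion number }\fn & 0&0&0&0&1&-1&0&0&0
\end{array} \]
The translation $\del$ raises $\Delta$ and $n$ by one. The differential raises $\gh$ by one and preserves the other gradings. On $\W$ and on $C'$ we have $n=\Delta-m/2$, and the spaces of fixed $\Delta$ are finite dimensional. The BRST current is primary of weight one for the free field Virasoro element defining $\Delta$, so this element is a cocycle in $C$, respectively $C'$.

The space $F\ot\A$ is the supercommutative algebra on the creation operators. Define the {\it length} $p$ of a monomial to be the number of its factors of types $\gamma,\beta,I,J,\eta^\pm$; the factors $\psi,\chi$ are not counted. On $C$ and $C'$ the terms of $Q$ containing $c_0$ or $b_0$ drop out, and
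\begin{equation}\label{Q}
Q=\sum_{k\neq0}\frac1k\,\eta^{+A}_{-k}\,\mu_{A,k}
+i\kappa\sum_{\substack{k+l+r=0\\ klr\neq0}}\frac{f_{ABC}}{kl}\,\eta^{+A}_k\eta^{+B}_l\eta^{-C}_r
\end{equation}
with a real constant $\kappa=\pm\frac12$. No term consists only of creation operators, or only of annihilation operators. Therefore
\[ Q=Q_++Q_-, \]
where $Q_\pm$ changes the length by $\pm1$. In particular $Q_+^2=0$.

The creation operators of $\eta^+,\gamma,\beta,b$ are dual to the subspaces $\g z^{i+1}$, $\g z^i\xi_1$, $\g z^i\xi_2$, $\g z^i\xi_1\xi_2$ ($i\geq0$) of $\Lg$. On $C$ the operator $Q_+$ is a derivation of the supercommutative product. Up to signs it is given on generating series by
\[ c\mapsto\tfrac12[c,c],\quad\gamma\mapsto[c,\gamma],\quad\beta\mapsto[c,\beta],\quad b\mapsto[\gamma,\beta]+[c,b], \]
with $c_0$ set to zero. This is the relative Chevalley-Eilenberg differential, so
\[ H(C,Q_+)=H^*(\Lg,\g), \]
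with $p$ as the cohomological degree. A cochain of degrees $(i,j_1,j_2)$ in $(z,\xi_1,\xi_2)$ has $\gh=p-j_1-j_2$, $n=i+j_2$ and $m=j_1-j_2$. The series we wish to compute are
\begin{align*}
\Po_N(q,t_1,t_2,a)&=\sum\dim H^p(\Lg,\g)_{i,j_1,j_2}\,(-a)^{p-j_1-j_2}q^it_1^{j_1}t_2^{j_2},\\
P_N(q,t,a)&=\sum\dim V^k_{n,m}\,(-a)^kq^nt^m.
\end{align*}

\medskip
{\it 2.2 Properties}

{\bf Proposition 2.2} {\it As graded vector spaces, $H(\W,Q)\cong V\ot(\wedge\g^*)^G$. The same holds for $\sll_N$.}

{\it Proof.} An invariant $\omega\in(\wedge\g^*)^G$ gives a cocycle $\omega(c)\in\W$. Hence $\omega\ot v\mapsto\omega(c)_{(-1)}v$ is a chain map $(\wedge\g^*)^G\ot C\to\W$. Write $\W=\wedge(c_0)\ot F$, and filter both sides by the ghost number of the second factor. On the associated graded spaces our map is the inclusion of $(\wedge\g^*)^G\ot F^G$ in the Chevalley-Eilenberg complex of $\g$ with coefficients in $F$. This is a quasi-isomorphism, because $\g$ is reductive and $F$ is semisimple. The filtrations are finite for each $\Delta$. $\Box$

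{\bf Proposition 2.3} {\it The VOSA $V'$ is simple.}

{\it Proof.} For $u,v\in F\ot\A$ of the same conformal weight, let $B(u,v)$ be the vacuum coefficient of $(e^{L_1}u)(z)v$ at $z=1$. Up to nonzero factors depending on the degrees, this is the invariant bilinear form of {\bf [FHL]}. For free fields it is the usual pairing of Fock spaces, so it is nondegenerate. It is $G$-invariant, and thus remains nondegenerate on $C'$.

The operator $Q$ is a derivation, commutes with $L_1$, and vanishes in conformal weight zero. Hence $B(Qu,v)=\pm B(u,Qv)$, and $B$ induces a nondegenerate pairing on $V'$. A nonzero ideal of $V'$ is stable under $L_0$, so it contains a homogeneous $v\neq0$. Choosing $u$ with $B(u,v)\neq0$, we see that it contains the vacuum. $\Box$

{\bf Proposition 2.4} {\it There are linear isomorphisms}
\[ V\cong H(C,Q_+),\qquad V'\cong H(C',Q_+) \]
{\it preserving $\Delta$, $m$, $\gh$ and $\fn$. In particular $P_N(q,t,a)=\Po_N(q,t,q/t,a)$.}

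{\it Proof.} We treat $C'$; for $C$ one omits the framing fields. The group $SL_2$ acts on $F\ot\A$ by automorphisms, with $(\eta^+,\eta^-)$ spanning the standard representation and the other generators fixed. It commutes with $G$ and preserves the length.

The operator (\ref{Q}) has weight one for this action. It commutes with the raising operator $\eta^-\mapsto\eta^+$, because $f_{ABC}\eta^{+A}_k\eta^{+B}_l\eta^{+C}_r$ is symmetric in $k,l,r$ and
\[ \frac1{kl}+\frac1{lr}+\frac1{rk}=0\qquad\mbox{when }k+l+r=0. \]
So $Q$ is the highest weight vector of a two dimensional representation. The other weight space is spanned by $\tilde Q=\sigma Q\sigma^{-1}$, where $\sigma\eta^+=\eta^-$ and $\sigma\eta^-=-\eta^+$. Applying the lowering operator to $Q^2=0$, we get
\begin{equation}\label{anti}
[Q,\tilde Q]=0\quad\mbox{on }C'.
\end{equation}

Let $(y,\pi)$ be any of the pairs $(\gamma^A,\beta^A)$, $(I^i,J_i)$. The Fock space has a positive definite Hermitian form for which, when $r>0$,
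\[ y_{-r}^\dagger=\pi_r,\quad\pi_{-r}^\dagger=-y_r,\quad
(\eta^+_{-r})^\dagger=\eta^-_r,\quad(\eta^-_{-r})^\dagger=-\eta^+_r,\quad
\psi_{-r}^\dagger=\chi_r,\quad\chi_{-r}^\dagger=\psi_r. \]
It is invariant under $U(N)$. For an operator $T$ which changes the length by $d$, put $T^*=i^{-d}T^\dagger$, and extend additively. This operation is antilinear and reverses products. For all $r$ we have
\[ y_r^*=-i\pi_{-r},\quad\pi_r^*=iy_{-r},\quad
(\eta^\pm_r)^*=-i\,\sigma(\eta^\pm_{-r}),\quad\psi_r^*=\chi_{-r}. \]
Since $e_A$ is Hermitian, $\mu_{A,k}^*=\mu_{A,-k}$ for $k\neq0$. Substituting in (\ref{Q}) gives $Q^*=i\tilde Q$, that is,
\[ Q_+^\dagger=-\tilde Q_-,\qquad Q_-^\dagger=\tilde Q_+. \]
The components of (\ref{anti}) which change the length by $0$ and by $2$ now read
\[ [Q_+,Q_+^\dagger]=[Q_-,Q_-^\dagger],\qquad[Q_+,Q_-^\dagger]=0. \]
Therefore $[Q,Q^\dagger]=2[Q_+,Q_+^\dagger]$. Both cohomologies are isomorphic to the kernel of this Laplacian. $\Box$

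\bigskip
{\bf 3 Ghost Number as a Fermion Number}

{\it 3.1 The Vanishing Theorem}

The field $Y=J_i\psi^i$ has regular operator products with the currents $\mu_A$ and with itself. It is therefore a cocycle in $C'$, and its residue
\[ \delta=Y_{(0)} \]
is an odd derivation with $\delta^2=[Q,\delta]=0$. It raises $\fn$ by one and preserves $\gh$.

{\bf Theorem 3.1} {\it (i) $V'$ is concentrated in ghost number zero.}

{\it (ii) $\delta$ acts by zero on $V'$.}

{\it Proof.} Let $U\subset\g\oplus\C^N$ be the set of pairs $(\gamma,I)$ such that $\gamma$ has distinct eigenvalues and $I$ is a cyclic vector for $\gamma$. It is affine and open, and $G$ acts freely on it.

In $F\ot\A$, replace the polynomials in the weight zero creation operators of $\gamma$ and $I$ by regular functions on $U$. The result is a vertex algebra in which Wick's theorem remains valid {\bf [MSV]}. Its $G$-invariants form a complex $C'_U\supset C'$. The part of $C'_U$ with $n=0$ lies in ghost number zero, so the vacuum is not exact. By Proposition~2.3, the homomorphism
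\[ V'\to H(C'_U,Q) \]
is injective. It suffices to prove both statements for $H(C'_U,Q)$.

(i) In this part only, index the creation operators of each field by the power of $z$ which they multiply. Write $y_k$ for those of $(\gamma,I)$ and $\pi_k$ for those of $(\beta,J)$. Thus $y_0$ is a point of $U$, and the ghosts are $c_k$ ($k\geq1$) and $b_k$ ($k\geq0$).

Filter $C'_U$ by the number of factors $\beta,J,\chi,b$. On the associated graded space only single contractions survive, and $Q$ becomes the classical BRST differential. This is a derivation, and it is linear over the functions on $U$ because $c_0$ is absent.

Filter again, by the degree in all the variables other than $y_0$. The leading part of the differential is then, up to signs,
\[ y_k\mapsto c_k\cdot y_0\quad(k\geq1),\qquad
b^A_k\mapsto\langle\pi_k,e_A\cdot y_0\rangle\quad(k\geq0), \]
and it kills the remaining generators. These are the symmetric extensions of the bundle maps $T^*U\to\g^*$ and $\g\to TU$ given by the action. The action is free, so the first map is surjective and the second is injective on every fiber. The cohomology is thus the symmetric algebra on the kernels, the cokernels, and the variables $\psi_k,\chi_k$. All of these have ghost number zero. Taking $G$-invariants is exact, and both filtrations are finite in each weight $n$. This proves (i).

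(ii) We show that $Y$ is cohomologous to a total derivative. On $U\times\Pi\C^N$ there is a unique odd $\g$-valued function $X$ such that
\[ [X,\gamma]=0,\qquad XI=\psi. \]
It is regular and $G$-equivariant. It is a polynomial in $\gamma$ with odd coefficients, so $X^2=0$. Now $X^Ab^A$ belongs to $C'_U$. By equivariance the terms of $Q(X^Ab^A)$ containing $c$ cancel, and
\[ Q(X^Ab^A)=-X^A_{(-1)}\mu_A=-:X^A\mu_A:\ \pm\ \omega. \]
Here $:\ :$ is the normal ordering of free fields, and $\omega$ is the single contraction.

The term $:X^A\mu_A:$ is the momentum of the vector field by which $X$ acts. The components of this vector field along $\gamma,I,\psi$ are
\[ [X,\gamma]=0,\qquad XI=\psi,\qquad X\psi=X^2I=0. \]
Hence $:X^A\mu_A:\,=\pm Y$.

To compute $\omega$, let $x=(\gamma,I,\psi)$, and write $D_vX$ for the derivative of $X$ along $v$. The contraction is $\sum_AD_{e_A\cdot x}X^A$, with $\del$ applied only to the first derivatives of $X$. By equivariance $\sum_AD_{e_A\cdot x}X^A$ is the trace of $\pm\operatorname{ad}X$, which is zero. So we may move $\del$ onto $e_A\cdot x$. Up to sign, $\omega$ is the invariant one-form
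\[ v\mapsto\tr_{\g}\big(e\mapsto D_{e\cdot v}X\big), \]
evaluated at $v=\del x$. We claim that this one-form is $d\tr X$.

By invariance we may take $\gamma=\operatorname{diag}(\gamma_i)$. Then $X=\operatorname{diag}(X_i)$ with $X_i=\psi^i/I^i$. For a tangent vector $v=(\dot\gamma,\dot I,\dot\psi)$, differentiating the equations for $X$ gives
\[ (D_vX)_{ij}=\dot\gamma_{ij}\,\frac{X_i-X_j}{\gamma_i-\gamma_j}\quad(i\neq j),\qquad
(D_vX)_{ii}\,I^i=\dot\psi^i-X_i\dot I^i-\sum_{j\neq i}(D_vX)_{ij}I^j. \]
We compute the trace in the basis of matrix units $E_{ij}$. For $i\neq j$, the $(i,j)$ entry of $D_{E_{ij}\cdot v}X$ is
\[ (\dot\gamma_{jj}-\dot\gamma_{ii})\,\frac{X_i-X_j}{\gamma_i-\gamma_j}. \]
This is antisymmetric in $i,j$, so these contributions cancel in pairs. The vectors $E_{ii}\cdot v$ and $v$ have the same components $\dot\gamma_{ij}$ ($j\neq i$), $\dot I^i$ and $\dot\psi^i$. Thus the $(i,i)$ entry of $D_{E_{ii}\cdot v}X$ is $(D_vX)_{ii}$. The claim follows.

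The invariant function $\tr X$ is a cocycle, and we have shown that $Y=\pm\del\tr X$ in $H(C'_U,Q)$. The residue of a total derivative is zero. $\Box$

\medskip
{\it 3.2 The Comparison Theorem}

Put $D=p-\gh-\fn$. This degree is preserved by $Q_+$. On $C$ it equals $j_1+j_2$.

{\bf Theorem 3.2} {\it (i) There is an isomorphism of VOSA's $V\cong V'$ which preserves $\Delta$ and $m$, and carries ghost number to fermion number.}

{\it (ii) $H(C',Q_+)$ is concentrated in ghost number zero. There is a linear isomorphism}
\[ H^*(\Lg,\g)\cong H(C',Q_+) \]
{\it which preserves $\Delta$, $m$ and $D$, and carries ghost number to fermion number.}

{\it Proof.} Write $\delta=\delta_++\delta_-$ according to the change in length:
\[ \delta_+=\sum_{r>0}J_{i,-r}\psi^i_r,\qquad\delta_-=\sum_{r>0}\psi^i_{-r}J_{i,r}. \]
These are Koszul differentials. The first replaces $\chi_{-r}$ by $J_{-r}$, and the second replaces $I_{-r}$ by $\psi_{-r}$. Let $\A_+$ be the part of $\A$ of positive conformal weight, so that
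\[ C'=C\oplus(F\ot\A_+)^G. \]

(i) The space $C'$ with the operators $Q$ and $\delta$ is a double complex graded by $(\gh,\fn)$. It is finite dimensional for each $\Delta$. We compute its total cohomology in two ways.

First, $\A_+$ is acyclic for $\delta$. So $H(C',\delta)=C$, in fermion number zero. For $v\in C$, the framed differential of $v$ differs from the unframed one by an element of $(F\ot\A_+)^G$. The induced differential on $C$ is therefore the unframed $Q$, and the total cohomology in degree $k$ is the part of $V$ with $\gh=k$.

Second, by Theorem~3.1, $H(C',Q)=V'$ lies in ghost number zero and the induced differential is zero. So the total cohomology in degree $k$ is the part of $V'$ with $\fn=k$.

Both spectral sequences are compatible with all products $v_{(k)}w$, and each collapses to a single line. Hence both identifications are isomorphisms of VOSA's.

(ii) The first statement follows from Proposition~2.4 and Theorem~3.1(i).

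The components of $\delta^2=[Q,\delta]=0$ which raise the length by two show that $(C',Q_+,\delta_+)$ is again a double complex. Both of its differentials preserve $D$. The cohomology $H(\A_+,\delta_+)$ is spanned by the nonconstant monomials in the creation operators of $I$ and $\psi$. The center of $G$ acts nontrivially on each of these, and trivially on $F$. So $(F\ot\A_+)^G$ is acyclic for $\delta_+$. As in (i), the total cohomology is $H(C,Q_+)$.

Taking $Q_+$ first, the total cohomology is also the cohomology of $\delta_+$ on $H(C',Q_+)$. But in each conformal weight, Proposition~2.4 and part (i) give
\[ \dim H(C,Q_+)=\dim V=\dim V'=\dim H(C',Q_+). \]
So $\delta_+$ must vanish on $H(C',Q_+)$, and the assertion follows. $\Box$

\bigskip
{\bf 4 Poincar\'e Series}

{\it 4.1 The Constant Term Formula}

Let $|q|,|t_1|,|t_2|<1$. We write $\CT$ for the constant term of the Laurent expansion on a torus $|z_1|=\cdots=|z_N|=\rho$, where $|t_1t_2|<\rho<1$.

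{\bf Theorem 4.1} {\it The Poincar\'e series of $H^*(\gl_N\ot\C[z]\ot\wedge(\xi_1,\xi_2),\gl_N)$ is}
\begin{align*}
\Po_N=\frac1{N!}\CT\ \prod_{i\neq j}\Big(1-\frac{z_i}{z_j}\Big)
&\prod_{i,j}\frac{(qz_i/z_j;q)\,(t_1t_2z_i/z_j;q)}{(t_1z_i/z_j;q)\,(t_2z_i/z_j;q)}\\
\times&\prod_i\frac{(z_i/a;q)\,(qa/z_i;q)}{(z_i;q)\,(t_1t_2/z_i;q)}.
\end{align*}

{\it Proof.} On $C$, the monomial $q^it_1^{j_1}t_2^{j_2}$ in the definition of $\Po_N$ equals
\[ M=q^{\Delta-D/2}\,t_1^{(D+m)/2}\,t_2^{(D-m)/2}. \]
By Theorem~3.2(ii), $\Po_N$ is the trace of $(-a)^{\fn}M$ on $H(C',Q_+)$, and this space lies in ghost number zero. Since $Q_+$ preserves $\Delta,m,D$ and $\fn$, the series $\Po_N$ is also the trace of $(-1)^{\gh}(-a)^{\fn}M$ on $C'$.

Put $s=(t_1t_2)^{1/2}$. For $k\geq0$, the creation operators contribute the following factors to this trace:
\[ \begin{array}{cccc|cccc}
\gamma&\beta&\eta^+&\eta^-&I&J&\psi&\chi\\ \hline
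t_1q^k&t_2q^k&-q^{k+1}&-t_1t_2q^k&sq^k&sq^k&-aq^{k+1}/s&-sq^k/a
\end{array} \]
The first four lie in the adjoint representation. Let the maximal torus act on $J_i,\chi_i$ by $x_i$, and on $I^i,\psi^i$ by $x_i^{-1}$. Weyl's integration formula for the $G$-invariants, with $z_i=sx_i$, is the stated formula. The character of the Fock space converges absolutely on the chosen torus. $\Box$

{\bf Remark 4.2} {\it At $a=1$ the last product involves only nonpositive powers of the $z_i$, while the rest has total degree zero. So the last product drops out, and we recover the usual integral for the Euler characteristic (the Macdonald index). At $N=1$, Ramanujan's ${}_1\psi_1$ sum gives}
\[ \Po_1=\frac{(qa;q)\,(t_1t_2/a;q)}{(t_1;q)\,(t_2;q)}, \]
{\it which is the character of $F$, as it must be.}

\medskip
{\it 4.2 The Hook Formula}

{\bf Theorem 4.3} {\it For $|q|<|t|<1$, the Poincar\'e series of $V$ for $\gl_N$ is}
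\begin{equation}\label{hook}
P_N(q,t,a)=t^{-N(N-1)/2}\sum_{\lambda\vdash N}\ \prod_{(i,j)\in\lambda}
\frac{a^{i-1}t^{j-1}\,\theta(at^{i-j})}{(1-a^{h_{ij}})\,\theta(t^{h_{ij}})}.
\end{equation}

Here $i$ labels the rows of $\lambda$ and $j$ the columns. The right hand side is a power series in $q$ with rational coefficients, and these are to be expanded at $t=0$. Both sides are meromorphic, so we may assume that $t^k$ and $a^k$ are not in $q^{\Z}$ for any $k\neq0$.

We shall use the Kronecker function
\[ K_u(x)=\frac{(q;q)^2\,\theta(ux)}{\theta(u)\,\theta(x)}
=\sum_{k\in\Z}\frac{x^k}{1-uq^k}\qquad(|q|<|x|<1). \]
It satisfies $K_u(qx)=u^{-1}K_u(x)$. Its poles are simple and lie at $q^{\Z}$, and $K_u(x)\sim1/(1-x)$ at $x=1$. Frobenius' formula {\bf [Fr]} for a $d\times d$ determinant states that
\begin{equation}\label{frob}
\det K_u(x_i/y_j)=(q;q)^{2d}\,\frac{\theta(u\prod_ix_i/y_i)}{\theta(u)}\cdot
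\frac{\prod_{i<j}(x_j/y_j)\,\theta(x_i/x_j)\,\theta(y_j/y_i)}{\prod_{i,j}\theta(x_i/y_j)}.
\end{equation}

Call $1-\epsilon z_i$ and $1-\epsilon z_i/z_j$, with $\epsilon\in t^{\Z}q^{\Z}$, {\it linear factors}. Call a meromorphic function on $(\C^*)^N$ {\it logarithmic} if near every point it is a finite sum of terms $g/(\ell_1\cdots\ell_r)$. Here $g$ is holomorphic, and the $\ell$'s are linear factors which vanish at the point and have independent differentials. The {\it principal part} at the point is the homogeneous term of degree $-N$ in the local coordinates $\log z_i$.

{\bf Lemma 4.4} {\it Let $\Phi$ be logarithmic. Suppose that the substitution $z_i\mapsto qz_i$ multiplies $\Phi$ by $a^{-n_i}$, where each $n_i\geq1$. If all principal parts of $\Phi$ vanish, then $\Phi=0$.}

{\it Proof.} We use induction on $N$, the case $N=0$ being trivial. The pole of $\Phi$ along a divisor $\ell=0$ is at most simple. This divisor is a torus of dimension $N-1$, and the restriction of $\ell\Phi$ to it is logarithmic. Its multipliers have the same form: one $n_i$ is deleted, or two are replaced by their sum. Its principal parts are residues of those of $\Phi$, so they vanish. By induction the restriction is zero.

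Hence $\Phi$ is holomorphic on $(\C^*)^N$. The coefficient of $z_1^k$ in its Laurent series is killed by $q^k-a^{-n_1}\neq0$. $\Box$

{\it Proof of Theorem 4.3.} Set $t_1=t$ and $t_2=q/t$ in Theorem~4.1, and replace $z_i$ by $q/z_i$. By Proposition~2.4,
\[ P_N=\frac{(q;q)^{2N}}{N!}\CT\ \frac{\prod_{i\neq j}\theta(z_i/z_j)}{\prod_{i,j}\theta(tz_i/z_j)}\prod_i\frac{\theta(az_i)}{\theta(z_i)}, \]
on a torus of radius $\rho$ with $|q|<\rho<1$. For generic $u$, formula (\ref{frob}) turns this into
\begin{equation}\label{PPhi}
P_N=t^{-N(N-1)/2}\,\frac{\theta(u)}{\theta(ut^N)}\Big(\frac{\theta(a)}{(q;q)^2}\Big)^N\frac{\CT\Phi}{N!},
\end{equation}
where
\[ \Phi=\det\big[K_u(tz_i/z_j)\big]\prod_iK_a(z_i). \]
The function $\Phi$ has multiplier $a^{-1}$ in each variable. We shall write it as a sum of products whose constant terms are evident.

A {\it hook} is a sequence $(i_{-r},\ldots,i_0,\ldots,i_l)$ of distinct indices, with $r,l\geq0$ and with $i_0$ marked. To it we attach the function
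\[ T=K_{a^{r+l+1}}(z_{i_0})\prod_{k=1}^rK_{a^k}\Big(\frac{tz_{i_{k-r-1}}}{z_{i_{k-r}}}\Big)\prod_{k=1}^lK_{a^{-k}}\Big(\frac{tz_{i_{l-k}}}{z_{i_{l-k+1}}}\Big). \]
It is logarithmic and has multiplier $a^{-1}$ in each of its variables. We claim that
\begin{equation}\label{forest}
\Phi=\sum(-1)^{N-d}\det\big[K_u(t^{l_\alpha+r_\beta+1})\big]_{\alpha,\beta=1}^d
\ \prod_{\alpha=1}^d\Big(T_\alpha\prod_{\substack{-r_\alpha\leq k\leq l_\alpha\\ k\neq0}}K_a(t^k)\Big).
\end{equation}
The sum is over all partitions of $\{1,\ldots,N\}$ into an unordered set of hooks. Their number is $d$, and their shapes are $(r_\alpha,l_\alpha)$.

Expand the determinant in $\Phi$, and consider the term of a permutation $w$ near some point. Draw an arrow $i\to w(i)$ whenever $K_u(tz_i/z_{w(i)})$ is singular there. Along an arrow $z$ is multiplied by $t$ modulo $q^{\Z}$. So the arrows divide the indices into disjoint chains, with no cycles, and in each chain at most one factor $K_a(z_i)$ is singular. The singular factors are therefore independent, and $\Phi$ is logarithmic.

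The term contributes to the principal part exactly when every chain contains a singular $K_a(z_i)$. Marking these indices makes the chains into hooks. By quasi-periodicity we may then assume that $z_{i_k}=t^k$ on every hook.

Fix such a set of hooks. The permutations $w$ which produce it correspond to the permutations $\tau$ of the $d$ hooks: $w$ sends the last index of hook $\alpha$ to the first index of hook $\tau(\alpha)$. We have $\operatorname{sgn}w=(-1)^{N-d}\operatorname{sgn}\tau$. The regular factors take the values $K_u(t^{l_\alpha+r_{\tau(\alpha)}+1})$ and $K_a(t^k)$, $k\neq0$. The singular factors have the same principal part as $\prod T_\alpha$, and $\prod T_\alpha$ has no principal part at any inequivalent point. Summing over $\tau$, we see that the two sides of (\ref{forest}) have the same principal parts. Lemma~4.4 proves the claim.

The arguments of the Kronecker functions in $T$ form a system of coordinates on its torus, and each has modulus $\rho$ or $|t|$. Hence
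\[ \CT T=\frac1{(1-a^{r+l+1})\prod_{k=1}^r(1-a^k)\prod_{k=1}^l(1-a^{-k})}
=(-1)^l\,s_{(r|l)}. \]
Here $s_\lambda$ denotes the Schur function evaluated at $(1,a,a^2,\ldots)$, and $(r|l)$ is Frobenius' notation. We have used the formula ({\bf [Ma]}, I.3, Example~2)
\begin{equation}\label{schur}
s_\lambda=\prod_{(i,j)\in\lambda}\frac{a^{i-1}}{1-a^{h_{ij}}}.
\end{equation}

An ordered list of $d$ shapes of total size $N$ can be filled with indices in $N!$ ways. So $1/N!$ times the sum in (\ref{forest}) is $\sum_d1/d!$ times the sum over ordered lists of shapes. The determinant in (\ref{forest}) is antisymmetric in the $r$'s and in the $l$'s separately, while the product of the $K_a(t^k)$ is symmetric in each. We may therefore arrange $r_1>\cdots>r_d$ and $l_1>\cdots>l_d$, and replace $\prod_\alpha s_{(r_\alpha|l_\alpha)}$ by $\det[s_{(r_\alpha|l_\beta)}]$. By Giambelli's formula ({\bf [Ma]}, I.3, Example~9), this determinant is $s_\lambda$ for $\lambda=(r_1,\ldots,r_d\,|\,l_1,\ldots,l_d)$. Thus
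\begin{equation}\label{CTPhi}
\frac{\CT\Phi}{N!}=\sum_{\lambda\vdash N}(-1)^{\sum r_\alpha}\,s_\lambda\,
\det\big[K_u(t^{l_\alpha+r_\beta+1})\big]\prod_{\substack{(i,j)\in\lambda\\ i\neq j}}K_a(t^{i-j}).
\end{equation}

It remains to simplify each term. Apply (\ref{frob}) with $x_\alpha=t^{l_\alpha+1}$ and $y_\beta=t^{-r_\beta}$. The determinant equals
\[ (q;q)^{2d}\,\frac{\theta(ut^N)}{\theta(u)}\;t^{\sum_\alpha(\alpha-1)(r_\alpha+l_\alpha+1)}\,
\frac{\prod_{\alpha<\beta}\theta(t^{r_\alpha-r_\beta})\,\theta(t^{l_\alpha-l_\beta})}{\prod_{\alpha,\beta}\theta(t^{l_\alpha+r_\beta+1})}. \]
Since $\theta(t^{-k})=-t^{-k}\theta(t^k)$, the last product in (\ref{CTPhi}) equals
\[ (-1)^{\sum r_\alpha}\,t^{\sum r_\alpha(r_\alpha+1)/2}\Big(\frac{(q;q)^2}{\theta(a)}\Big)^{N-d}
\frac{\prod_{i\neq j}\theta(at^{i-j})}{\prod_\alpha\big(\prod_{k=1}^{r_\alpha}\theta(t^k)\prod_{k=1}^{l_\alpha}\theta(t^k)\big)}. \]
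The signs cancel, and the two exponents of $t$ add up to $\sum_{(i,j)\in\lambda}(j-1)$.

The hook lengths inside the $d\times d$ square of $\lambda$ are the numbers $l_\alpha+r_\beta+1$. Those in row $\alpha$ outside the square are $1,\ldots,r_\alpha$ with the $r_\alpha-r_\beta$ ($\beta>\alpha$) removed, and similarly for the columns. So the theta functions of powers of $t$ combine to $\prod\theta(t^{h_{ij}})^{-1}$.

When we substitute in (\ref{PPhi}), the variable $u$ and the powers of $(q;q)$ disappear. A factor $\theta(a)^d$ is left, which accounts for the diagonal boxes. Together with (\ref{schur}) this gives (\ref{hook}). $\Box$

{\bf Corollary 4.5} {\it The Poincar\'e series of the cohomology $H(\W,Q)$ of the vertex operator Weil algebra is}
\[ P_N\prod_{i=1}^N(1-a^{2i-1})\quad\mbox{\it for }\gl_N,\qquad
\frac{P_N}{P_1}\prod_{i=2}^N(1-a^{2i-1})\quad\mbox{\it for }\sll_N, \]
{\it where $P_1=\theta(a)/\big((1-a)\theta(t)\big)$. The relative cohomologies for $\sll_N$ have Poincar\'e series $P_N/P_1$ and $\Po_N/\Po_1$.}

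{\it Proof.} The complex for $\gl_N$ is the tensor product of that for $\sll_N$ with that for $\gl_1$, and the latter has zero differential. The algebra $(\wedge\g^*)^G$ is exterior on generators of degrees $2i-1$. Now apply Proposition~2.2. $\Box$

\medskip
{\it 4.3 Examples}

For $\sll_2$, Theorem~4.3 and Jacobi's triple product identity give
\begin{align*}
\frac{P_2}{P_1}&=\frac{\theta(a/t)+(a/t)\,\theta(at)}{(1-a^2)\,\theta(t^2)}\\
&=\sum_{k\geq0}(-1)^k\,(a^{-k}+a^{2-k}+\cdots+a^k)\,
\frac{q^{k(k+1)/2}\,t^k\,\big(1-(q/t^2)^{k+1}\big)}{(q;q)\,\theta(t^2)}.
\end{align*}
The last fraction is the character of the Weyl module of affine $\sll_2$ at level $-3/2$ with highest weight $k$. So the series agrees with Adamovi\'c's decomposition {\bf [Ad]} of the simple ${\cal N}=4$ superconformal algebra of central charge $-9$. The coefficient of $q$ is
\[ \frac{1+t^2-(a+a^{-1})\,t}{1-t^2}. \]
Hence the four infinite families of weight one classes found in {\bf [A2]}, of ghost numbers $-1,0,0,1$, exhaust the relative cohomology in that weight.

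For $\sll_3$ the three partitions give
\[ \frac{P_3}{P_1}=\frac{\theta(a/t)\,\theta(a/t^2)+(a/t)^3\,\theta(at)\,\theta(at^2)}{(1-a^2)(1-a^3)\,\theta(t^2)\,\theta(t^3)}
+\frac{a\,t^{-2}\,\theta(at)\,\theta(a/t)}{(1-a)(1-a^3)\,\theta(t)\,\theta(t^3)}. \]
The individual terms have poles at roots of unity in $a$. By Theorem~4.3 these cancel in the sum, for every $N$.

{\bf Remark 4.6} {\it Propositions~2.2--2.4 hold for any reductive Lie algebra. Type~A enters in Theorem~3.1, where we need a representation on which the maximal torus acts with a free open orbit. No other simple type has one, and for those types the dimensions remain to be found.}

\bigskip
REFERENCES.

[Ad] D. ADAMOVI\'C, A realization of certain modules for the $N=4$ superconformal algebra and the affine Lie algebra $A_2^{(1)}$, {\it Transform. Groups} {\bf 21} (2016), 299-327.

[A1] F. AKMAN, On some generalizations of Batalin-Vilkovisky algebras, {\it J. Pure Appl. Algebra} {\bf 120} (1997), 105-141.

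[A2] F. AKMAN, Some cohomology operators in 2-D field theory, preprint hep-th/9307153.

[ADS] T. ARAKAWA, X. DAI, AND B. SONG, Faithful localization of vertex algebra modules, preprint arXiv:2610.34953.

[AKM] T. ARAKAWA, T. KUWABARA, AND S. M\"OLLER, Hilbert schemes of points in the plane and quasi-lisse vertex algebras with ${\cal N}=4$ symmetry, preprint arXiv:2309.17308.

[BG] C. BEEM AND N. GARNER, On the semi-infinite cohomology of graded-unitary vertex algebras, preprint arXiv:2509.10364.

[BLL] C. BEEM, M. LEMOS, P. LIENDO, W. PEELAERS, L. RASTELLI, AND B. C. VAN REES, Infinite chiral symmetry in four dimensions, {\it Commun. Math. Phys.} {\bf 336} (2015), 1359-1433.

[BMR] F. BONETTI, C. MENEGHELLI, AND L. RASTELLI, VOAs labelled by complex reflection groups and 4d SCFTs, preprint arXiv:1810.03612.

[BDF] J. BOURDIER, N. DRUKKER, AND J. FELIX, The exact Schur index of ${\cal N}=4$ SYM, {\it JHEP} {\bf 11} (2015), 210.

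[CLW] C.-M. CHANG, Y.-H. LIN, AND J. WU, On $\frac18$-BPS black holes and the chiral algebra of ${\cal N}=4$ SYM, preprint arXiv:2310.20086.

[CY] C.-M. CHANG AND X. YIN, 1/16 BPS states in ${\cal N}=4$ super-Yang-Mills theory, {\it Phys. Rev.} {\bf D88} (2013), 106005.

[CCG] K. COSTELLO, T. CREUTZIG, AND D. GAIOTTO, Higgs and Coulomb branches from vertex operator algebras, {\it JHEP} {\bf 03} (2019), 066.

[FF] B. FEIGIN AND E. FRENKEL, Semi-infinite Weil complex and the Virasoro algebra, {\it Commun. Math. Phys.} {\bf 137} (1991), 617-639.

[FGT] S. FISHEL, I. GROJNOWSKI, AND C. TELEMAN, The strong Macdonald conjecture and Hodge theory on the loop Grassmannian, {\it Ann. Math.} {\bf 168} (2008), 175-220.

[FGZ] I. B. FRENKEL, H. GARLAND, AND G. J. ZUCKERMAN, Semi-infinite cohomology and string theory, {\it Proc. Natl. Acad. Sci. USA} {\bf 83} (1986), 8442-8446.

[FHL] I. B. FRENKEL, Y.-Z. HUANG, AND J. LEPOWSKY, On axiomatic approaches to vertex operator algebras and modules, {\it Memoirs AMS} {\bf 104} (1993).

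[Fr] G. FROBENIUS, \"Uber die elliptischen Functionen zweiter Art, {\it J. Reine Angew. Math.} {\bf 93} (1882), 53-68.

[GO] D. GAIOTTO AND T. OKAZAKI, Sphere correlation functions and Verma modules, {\it JHEP} {\bf 02} (2020), 133.

[He] Y. HE, Casimir multiplets suffice: strong generation in ${\cal N}=4$ $SU(N)$ SYM, preprint arXiv:2610.24594.

[LV] A. LEVIN AND A. VARCHENKO, Cohomology of the complement to an elliptic arrangement, in ``Configuration Spaces'', Edizioni della Normale, Pisa, 2012.

[Ma] I. G. MACDONALD, ``Symmetric Functions and Hall Polynomials'', 2nd ed., Oxford University Press, 1995.

[MSV] F. MALIKOV, V. SCHECHTMAN, AND A. VAINTROB, Chiral de Rham complex, {\it Commun. Math. Phys.} {\bf 204} (1999), 439-473.

\end{document}
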